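# Ornstein–Zernike decay and analyticity of the correlation length in the whole ordered phase of the Ising model in $d\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the nearest-neighbour Ising model on $\mathbb Z^d$, $d\ge3$, in zero field, we prove Ornstein–Zernike asymptotics for the truncated two-point function at every $\beta>\beta_c$ and in every direction. We also prove that the inverse correlation length and the amplitude are jointly analytic in the temperature and the direction. Such results were previously known only at very low temperature.

## 1. Introduction

Let $\langle\cdot\rangle^+_\beta$ be the plus state of the zero-field Ising model on $\mathbb Z^d$, with weight $e^{\beta\sigma_u\sigma_v}$ on each edge. Put
$$G_\beta(x)=\langle\sigma_0\sigma_x\rangle^+_\beta-\langle\sigma_0\rangle^+_\beta\langle\sigma_x\rangle^+_\beta,\qquad \tau_\beta(x)=-\lim_{n\to\infty}\tfrac1n\log G_\beta(\lfloor nx\rfloor),$$
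and $K_\beta=\{t\in\mathbb R^d: t\cdot x\le\tau_\beta(x)\text{ for all }x\}$.

**Theorem 1.** *Let $d\ge3$.*

*(a) For every $\beta>\beta_c$ there is a function $\Psi_\beta>0$ on $\mathbb S^{d-1}$ such that, uniformly as $|x|\to\infty$,*
$$G_\beta(x)=\frac{\Psi_\beta(x/|x|)}{|x|^{(d-1)/2}}\,e^{-\tau_\beta(x)}\big(1+O(|x|^{-1})\big).$$
*The surface $\partial K_\beta$ is analytic and has positive principal curvatures.*

*(b) For every $\beta>\beta_c$ the mass is isolated: there are $a,c>0$ such that*
$$\sum_{y\in\mathbb Z^{d-1}}G_\beta(n,y)=a\,e^{-n\tau_\beta(e_1)}\big(1+O(e^{-cn})\big).$$

*(c) The functions $\tau_\beta(\nu)$ and $\Psi_\beta(\nu)$ are jointly real analytic on $(\beta_c,\infty)\times\mathbb S^{d-1}$.*

### Previous results

Ornstein–Zernike (OZ) decay was proved for all $\beta<\beta_c$ by Campanino, Ioffe and Velenik [6], and in a nonzero field by Ott [18]. It is false in the ordered phase in $d=2$, where the prefactor is $|x|^{-2}$ (Wu [23]).

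In the ordered phase in $d\ge3$, sharp results required very large $\beta$. They are due to Schor [20] (particle structure), Bricmont and Fröhlich [4] (OZ decay along the axes), and O'Carroll and Barbosa [17] (a convergent expansion of the mass). For general $\beta>\beta_c$, the best result I know of is exponential decay, proved by Duminil-Copin, Goswami and Raoufi [10] and reproved in [14].

For supercritical Bernoulli percolation at fixed $p$, OZ decay of finite connections was recently proved by Aoun and Khettabi [2] and, with an exponential mass gap, by Fribergh and Hammond [11]. Both works use the independence of edges, and [2] lists the low-temperature Ising model as an open extension.

D'Alimonte and Gassmann [7] proved that $\tau_\beta$ is analytic for $\beta<\beta_c$. They note that their results do not cover truncated correlations in the ordered phase.

Theorem 1 settles the remaining off-critical regime. Together with [7], it shows that for $d\ge3$ the zero-field mass is analytic at every $\beta\in(0,\infty)\setminus\{\beta_c\}$.

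### Method and credits

We follow the scheme of [7]. One writes cluster weights as ratios of partition functions of subgraphs, shows that the mass gap survives at complex temperature, and concludes with the implicit function theorem and polar duality. Two ingredients of that scheme are missing in the ordered phase.

The first is the mass gap at real temperature. Section 6 shows that a long finite cluster of the double random current has a positive density of necks, where it reduces to a straight segment. The proof uses the coarse-grained boundary of Kesten and Zhang [16], an energy–entropy bound in the spirit of [5], and a surgery in the spirit of Kesten's pattern theorem [15]. Cutting a cluster where it is thin is also used in [2].

The second is mixing on subgraphs. In [7] it is uniform because deleting edges makes the model more subcritical. Here deletion pushes the model towards criticality. Section 5 proves mixing in the complement of a set with many necks. The use of double currents and partition function ratios in OZ theory goes back to [18].

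The interaction between pieces of a cluster is positive. This lets us replace the Ruelle operator of [7] by an exact scalar renewal equation (compare [3, 19]). We continue its pole to complex $\beta$ by a separate-analyticity argument of Bernstein–Siciak type [21].

## 2. Results used

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the sup norm. Distances refer to the latter, and $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$. Two points of a lattice are $*$-adjacent if they differ by at most one lattice step in each coordinate.

A *current* $\mathbf n$ on a finite graph assigns a nonnegative integer to each edge. Its weight is $w(\mathbf n)=\prod_e\beta^{\mathbf n_e}/\mathbf n_e!$, and its *sources* $\partial\mathbf n$ are the vertices of odd degree. An edge is *open* if $\mathbf n_e>0$. A random current with given sources is sampled proportionally to $w$.

**(A) Switching lemma** [1, 13]. Let $\mathbf m$ be a current with $k$ clusters on a graph with $v$ vertices. Then
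$$\sum_{\mathbf n\le\mathbf m,\ \partial\mathbf n=S}w(\mathbf n)w(\mathbf m-\mathbf n)=2^{\sum_e\mathbf m_e-v+k}\,w(\mathbf m)$$
if every cluster contains an even number of points of $S$. Otherwise the sum is zero.

**(B) Correlation bounds.** We have $G(x+y)\ge G(x)G(y)$ [12], and $G$ decays exponentially for $\beta>\beta_c$ [10]. Hence $\tau$ is a norm and
$$G(x)\le e^{-\tau(x)}\le e^{-t\cdot x}\qquad(t\in K_\beta).\tag{1}$$
The series $\hat G(\zeta)=\sum_xG(x)e^{\zeta\cdot x}$ converges when $\operatorname{Re}\zeta\in\operatorname{int}K_\beta$ and diverges at real points outside $K_\beta$. By the GHS inequality [13], the truncated function in a box $\Lambda$ with plus boundary condition satisfies $G_\Lambda(u,v)\le G(v-u)$.

**(C) Local uniqueness** (Gunaratnam, Panagiotis, Panis and Severo [14, Theorem 1.1]). Let $U(n)$ be the event that some cluster crosses $\Lambda_{8n}\setminus\Lambda_n$, and that any two clusters crossing $\Lambda_{4n}\setminus\Lambda_{2n}$ are connected in $\Lambda_{8n}\setminus\Lambda_n$. Let $\beta>\beta_c$. For the sum of two independent currents on $\Lambda_{10n}$, the probability of $U(n)$ tends to $1$, uniformly over their source sets in $\partial\Lambda_{10n}$.

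**(D) Complex bounds** (D'Alimonte and Gassmann [8, Theorems 1.2 and 1.4]). Let $\beta_0>\beta_c$, and let $\phi_\beta$ be the FK-Ising measure with $p=1-e^{-2\beta}$. There is a complex disc around $\beta_0$ on which $\phi_\beta[F]$ is holomorphic for every local $F\ge0$, with
$$|\phi_\beta[F]|\le2e^{C|\operatorname{supp}F|}\phi_{\beta_0}[F].$$
Also $\langle\sigma_0\rangle^+_\beta$ is analytic at $\beta_0$. We use (D) only for Theorem 1(c).

**(E) Boundary connectivity** [9, 22]. Let $\mathcal S\subset\mathbb Z^d$ be finite and connected. The points of $\mathcal S$ adjacent to the infinite component of its complement form a $*$-connected set.

**Conventions.** Fix $\beta_0>\beta_c$. Section 4 fixes a compact interval $J$ around $\beta_0$. The constants $c,C>0$ are uniform in $\beta\in J$ and in the height function $h$ introduced there. They do not depend on the scale $R$ introduced in Section 5, whereas $c_R,C_R$ may.

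## 3. Clusters and their weights

Let $\Lambda$ be a large box, and let $\Lambda^+$ be the graph obtained by collapsing its complement to one vertex $\mathfrak g$. For $V\subset\Lambda$, let $Z_V(S)$ be the total weight of currents on $\Lambda^+\setminus V$ with sources $S$. Put $Z_V=Z_V(\emptyset)$ and $Z=Z_\emptyset$. Since $Z_V(S)/Z_V$ is a spin correlation, $Z_V(S)\le Z_V$. As $\Lambda\uparrow\mathbb Z^d$,
$$\frac{Z_V}{Z}\longrightarrow\Phi(V):=\Big\langle\prod_{uv\text{ touching }V}e^{-\beta\sigma_u\sigma_v}\Big\rangle^+_\beta .$$
Adding one vertex to $V$ changes $\log\Phi(V)$ by at most $2d\beta$.

Let $\mathbf Q^{S,S'}$ give mass $w(\mathbf n_1)w(\mathbf n_2)/Z^2$ to each pair of currents on $\Lambda^+$ with sources $S,S'$. Its total mass is at most $1$. Clusters refer to $\mathbf n_1+\mathbf n_2$. By (A), for $u\neq v$,
$$G_\Lambda(u,v)=\mathbf Q^{\{u,v\},\emptyset}[u\nleftrightarrow\mathfrak g].\tag{2}$$

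A *pattern* $\gamma$ is a finite subgraph of $\mathbb Z^d$ whose edges are labelled odd or even. It has vertex set $V(\gamma)$ and $k(\gamma)$ components. The set $\partial\gamma$ consists of the vertices that meet an odd number of odd edges. An *animal* is a connected pattern, and $\gamma:u\to v$ denotes an animal with $\partial\gamma=\{u,v\}$. Define
$$W(\gamma)=2^{k(\gamma)-|V(\gamma)|}(\sinh2\beta)^{\#\text{odd}}(\cosh2\beta-1)^{\#\text{even}}\,\Phi(V(\gamma))^2 ,$$
and define $W_\Lambda$ likewise with $Z_V/Z$ in place of $\Phi(V)$. Changing $s$ vertices and labelled edges changes $W$ by a factor of at most $e^{Cs}$.

Say that $\gamma$ *occurs* if it is a union of clusters, with the prescribed parities. By (A),
$$W_\Lambda(\gamma)=\mathbf Q^{S,\,S\triangle\partial\gamma}[\gamma\text{ occurs}]\tag{3}$$
whenever $S\subset V(\gamma)$ has an even number of points in each component of $\gamma$.

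**Lemma 2.** *Let $u\ne v$, and let $S,Y$ be finite sets.*

*(a) The animals that contain $u,v$ and have $\partial\gamma=S$ have total weight at most $G(v-u)$, both for $W$ and for $W_\Lambda$.*

*(b) $G(v-u)=\sum_{\gamma:u\to v}W(\gamma)$.*

*(c) Fix a pattern $\gamma'$. Consider the patterns $\gamma$ such that $\partial\gamma=S$, $Y\subset V(\gamma)$, every component of $\gamma$ meets $Y$, and $\gamma'$ is a union of components of $\gamma$. Their total weight is at most $W(\gamma')$.*

*Proof.* By Fatou's lemma, it suffices to prove (a) and (c) in finite volume.

(a) By (3), the sum is at most $\mathbf Q^{\{u,v\},S\triangle\{u,v\}}[S\cup\{u,v\}\nleftrightarrow\mathfrak g]$. Fix both currents on the edges touching the cluster of $\mathfrak g$. On the remaining graph, removing the sources of $\mathbf n_2$ can only increase its partition function. Now apply (2) and (B).

(b) In finite volume this is (2) and (3). By (a), the animals leaving $\Lambda_N$ contribute at most $\sum_{y\notin\Lambda_N}G(y-u)$, uniformly in $\Lambda$. So the identity passes to the limit.

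(c) The events "$\gamma$ occurs" are disjoint, since $\gamma$ is then the union of the clusters meeting $Y$. Each implies that $\gamma'$ occurs. With $V'=V(\gamma')$, that event has $\mathbf Q^{S,\emptyset}$-mass at most $W_\Lambda(\gamma')Z_{V'}(S\setminus V')/Z_{V'}\le W_\Lambda(\gamma')$. ∎

## 4. Coarse graining

A *block* is a point $q\in L\mathbb Z^d$. Put $Q(q)=q+[-4L,4L]^d$ and $Q^+(q)=q+[-20L,20L]^d$. An *arm* of $q$ is an open path in $Q^+(q)$ from $Q(q)$ to distance $9L$ from $q$. Call $q$ *good* if the translate of $U(2L)$ by $q$ occurs, and *bad* otherwise. The definition of $U(2L)$ gives:

**(G)** A good block $q$ has an arm. Each of its arms is joined, inside $Q^+(q)$, to an arm of every neighbouring block.

Let $\mu=\mu(d)\ge3^d$ be such that at most $\mu^s$ $*$-connected sets of $s$ blocks contain a given block. Fix $\epsilon>0$ so that $\vartheta=e^4\mu\epsilon$ is sufficiently small, depending only on $d$.

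By (C), choose $L$ so that $U(2L)$ fails with probability less than $\epsilon^{41^d}$ at $\beta_0$, for all boundary sources. There are finitely many source sets, so this persists on a compact interval $J\subset(\beta_c,\infty)$ around $\beta_0$.

Any $s$ blocks include at least $s/41^d$ blocks with disjoint cubes $Q^+$. Conditioning on the currents outside these cubes gives, for the sum of two independent currents,
$$\mathbb P(s\text{ given blocks are all bad})\le\epsilon^s.\tag{4}$$
This holds provided their cubes $Q^+$ lie in the graphs of both currents and contain no source.

For a finite connected set $V$, let $[V]=\{q:Q(q)\cap V\ne\emptyset\}$. This is a connected set of blocks. Let $\Gamma(V)$ consist of the blocks of $[V]$ adjacent to the infinite component of its complement. By (E), $\Gamma(V)$ is $*$-connected. It has two further properties.

**(Γ1)** Every half-line in $\mathbb R^d$ starting in $V$ meets a cube $Q(q)$ with $q\in\Gamma(V)$. To see this, follow the half-line by a path of blocks whose cubes meet it, and take the last block in $[V]$.

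**(Γ2)** If $V$ is a cluster of diameter greater than $40L$, then every block of $\Gamma(V)$ is bad. Indeed, $V$ contains an arm of each block of $[V]$, and (G) applies.

A *height function* is a linear map $h$ with $h(e_1)=1$ and $|h(e_i)|\le1$ for all $i$. Its *layers* are $H_j=\{j\le h<j+1\}$, $j\in\mathbb Z$. An edge changes the layer index by at most one. Put $N_j=|V\cap H_j|$ and
$$\operatorname{size}(V)=\operatorname{diam}V+\sum_jN_j^{1/(d+1)}.$$

**Lemma 3.** *The animals $\gamma:0\to x$ with $\operatorname{size}V(\gamma)\ge s$ have total weight at most $Ce^{-cs}$.*

*Proof.* Write $V=V(\gamma)$ and $\Gamma=\Gamma(V)$. By (Γ1) and $*$-connectedness, $\operatorname{diam}V\le C|\Gamma|$, and $\Gamma$ lies within distance $C|\Gamma|$ of $0$.

Let $m_j$ be the number of cubes $Q(q)$, $q\in\Gamma$, that meet $H_j$. Let $y\in V\cap H_j$. Since $d\ge3$, the hyperplane $\{h=h(y)\}$ contains a two-dimensional plane through $y$. Every half-line from $y$ in that plane meets one of the $m_j$ cubes. A cube at distance $r$ subtends an angle at most $C/r$, so one of them is within $Cm_j$ of $y$. Hence $N_j\le Cm_j^{d+1}$, and $\operatorname{size}V\le C|\Gamma|$.

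We may assume that $s$ is large, so that $\operatorname{diam}V>40L$. By (3), (Γ2) and (4), the animals with a given $\Gamma$ have total weight at most $C\epsilon^{|\Gamma|}$. The constant accounts for the blocks near $0$ and $x$. There are at most $Cr^d\mu^r$ possible sets $\Gamma$ with $r$ blocks. Sum over $r\ge s/C$. ∎

In particular $G(x)\le Ce^{-c|x|}$. A single odd edge gives $G(e_i)\ge c$. Therefore
$$c|x|\le\tau_\beta(x)\le C|x|\qquad(\beta\in J).\tag{5}$$

## 5. Decoupling

For disjoint finite sets $A,B,F$, define
$$I(A,B\,|\,F)=\log\frac{\Phi(A\cup B\cup F)\,\Phi(F)}{\Phi(A\cup F)\,\Phi(B\cup F)},\qquad I(A,B)=I(A,B\,|\,\emptyset).$$
Put $V=A\cup B\cup F$. Call a block *free* if its distance to $V$ exceeds $30L$.

**Lemma 4.** *Suppose that no edge joins $A$ to $B$. Then $I(A,B|F)\ge0$. Moreover, there is a random set $\omega$ of open edges of $\mathbb Z^d\setminus V$ such that:*

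1. *any $s$ free blocks are all bad with probability at most $\epsilon^s$;*
2. *given all other edges, each edge is open with probability at least $1-1/\cosh\beta$;*
3. *$1-e^{-I(A,B|F)}\le\mathbb P(\mathcal E)$, where $\mathcal E$ is the event that some finite cluster of $\omega$ contains a neighbour of $A$ and a neighbour of $B$.*

*Proof.* Take independent sourceless currents $\mathbf n_1$ on $\Lambda^+\setminus V$ and $\mathbf n_2$ on $\Lambda^+\setminus F$. Write $\mathbf n_2=\mathbf n_A+\mathbf n_B+\mathbf n'$, according to whether an edge touches $A$, touches $B$, or touches neither. Let $\omega$ be the set of open edges of $\mathbf n_1+\mathbf n'$.

Property 1 is (4). Property 2 follows by conditioning on the parity of $\mathbf n_1$ at the edge.

The sets $S_A=\partial\mathbf n_A$ and $S_B=\partial\mathbf n_B$ lie outside $V$ and consist of neighbours of $A$ and of $B$ respectively. Summing over such $\mathbf n_A,\mathbf n_B$,
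$$Z_VZ_F=\sum w(\mathbf n_A)w(\mathbf n_B)\,Z_V\,Z_V(S_A\triangle S_B),$$
$$Z_{A\cup F}Z_{B\cup F}=\sum w(\mathbf n_A)w(\mathbf n_B)\,Z_V(S_A)\,Z_V(S_B).$$
By (A), the second quantity divided by the first is the probability that every cluster of $\omega$ contains an even number of points of $S_A$. Hence $I\ge0$.

If that event fails, at least two clusters contain an odd number of points of $S_A$, and one of them avoids $\mathfrak g$. This cluster contains an even number of points of $S_A\triangle S_B$, so it also meets $S_B$.

It remains to let $\Lambda\uparrow\mathbb Z^d$. Since $Z_{V\cup V'}(S)\le Z_{V'}$, a given animal $\gamma'\subset\Lambda$ is a cluster of $\mathbf n_1+\mathbf n'$ with probability at most $C_VW_\Lambda(\gamma')$, where $C_V$ does not depend on $\Lambda$. In that case $\partial\gamma'$ consists of neighbours of $V$, which leaves finitely many choices for it. By Lemma 2(a), the probability that a cluster avoiding $\mathfrak g$ neighbours $A$ and leaves $\Lambda_N$ tends to $0$ as $N\to\infty$, uniformly in $\Lambda$. Hence any subsequential weak limit of $\omega$ has properties 1–3. ∎

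**Lemma 5.** *Let $\ell$ be an affine function with $\|\nabla\ell\|=1$. If $A\subset\{\ell<0\}$ and $B\subset\{\ell\ge0\}$, then*
$$1-e^{-I(A,B)}\le C\sum_{a\in A}e^{c\ell(a)}.$$

*Proof.* By enlarging $C$, we may assume that $\ell\le-100dL$ on $A$. Let $\mathbf e$ be a signed coordinate vector along which $\ell$ has slope $1$. Let $\mathcal C$ be a cluster realising $\mathcal E$.

Apply (Γ1) to the half-line in direction $-\mathbf e$ from a neighbour of $A$ in $\mathcal C$, and to the half-line in direction $\mathbf e$ from a neighbour of $B$ in $\mathcal C$. Join the two resulting blocks by a self-avoiding $*$-path in $\Gamma(\mathcal C)$. Stop this path at its first block with $\ell\ge-40dL$.

Take the last block of the stopped path that is within $31L$ of some point $a-s\mathbf e$, with $a\in A$ and $s\in\mathbb Z_{\ge0}$. It exists because the first block qualifies. The blocks after it are free and bad, and there are at least $(|\ell(a)|+s)/(dL)-71$ of them. A union bound over $a$, $s$ and this final part of the path proves the lemma. ∎

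Call an integer $a$ *$\Theta$-tempered* for $V$ if $N_j\le\Theta(1+|j-a|)^{d+1}$ for all $j$.

**Corollary 6.** *If $a$ is $\Theta$-tempered for $A\cup B$, with $A\subset\{h<a\}$ and $B\subset\{h\ge a\}$, then $I(A,B)\le C(\Theta)$.*

*Proof.* Choose $r=r(\Theta)$ so that the bound of Lemma 5 is at most $1/2$ for $A\cap\{h<a-r\}$ and $B$. The number of remaining vertices of $A$ is bounded in terms of $\Theta$, and each changes $I$ by at most $4d\beta$. ∎

We now introduce necks. Write $y=(y_1,y^\perp)$. A *column* is a lattice line parallel to $e_1$. It has exactly one vertex in each layer. Let $R$ be a large multiple of $4$, and put
$$D=R^{d+4},\qquad T=(2D+1)^{d-1}.$$
The *window* of an integer $b$ is the union of the layers $H_j$ with $|j-b|\le R/4$. For a finite connected set $V$, call $b$:

- *narrow* if the part of $V$ in the window lies in a cylinder $\{\|y^\perp-y_0\|\le D\}$ with $y_0\in\mathbb Z^{d-1}$;
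- *admissible* if it is narrow and $T$-tempered;
- a *neck* if it is admissible and $V$ coincides with a single column in the layers $|j-b|\le R/4-2$.

The *neck point* of a neck $b$ is the vertex of $V$ in $H_b$.

**Lemma 7.** *Let $R$ be large. Let $b_1<\dots<b_k$ be necks of a finite connected set $V$, at mutual distance at least $R$. Put $A=V\cap\{h<b_1\}$, $B=V\cap\{h\ge b_k+1\}$ and $F=V\setminus(A\cup B)$. Then*
$$1-e^{-I(A,B|F)}\le C_Re^{-c_Rk}.$$

*Proof.* We may assume $k\ge2$. We bound $\mathbb P(\mathcal E)$ in Lemma 4. Let $z_m$ be the $m$-th neck point, and put $\varrho_m(y)=\|y^\perp-z_m^\perp\|$ and $\Delta=200dL$. Define two sets around $z_m$.

- The *plug* $O_m$ is the subgraph induced on $\{y:0<\varrho_m(y)\le50L,\ |(y-z_m)_1|\le\Delta\}$.
- The *collar* is the set of blocks $q$ with $40L\le\varrho_m(q)\le100L$ and $|(q-z_m)_1|\le\Delta$.

Both are connected because $d\ge3$. For large $R$, plugs avoid $V$, collar blocks are free, and the regions belonging to different necks are far apart.

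Call a block *near* if it is within $100L$ of $V$, and *far* otherwise. The cube $Q^+$ of a far block meets no plug.

*Step 1: most necks are clean.* Say that a $*$-connected set $\mathcal K$ of free blocks *spoils* $m$ if it contains a block within $101L$ of $V$ and a block $q$ with $|h(q-z_m)|\le2\Delta$. Call $m$ *clean* if no $*$-component of the set of free bad blocks spoils it.

These components are almost surely finite, and a component $\mathcal K$ spoils at most $|\mathcal K|$ indices. Let $N$ be the number of indices that are not clean. Summing over the possible families of disjoint spoiling components gives
$$\mathbb E\,e^{4N}\le\exp\sum_{m=1}^k\Sigma_m,\qquad\Sigma_m=\sum_{\mathcal K\text{ spoils }m}(e^4\epsilon)^{|\mathcal K|}.$$
One $*$-step changes $h$ by at most $dL$, so
$$\Sigma_m\le2\sum_{q:\ \operatorname{dist}(q,V)\le101L}\vartheta^{\,1+(|h(q-z_m)|-2\Delta)_+/(dL)}.$$

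The blocks within $101L$ of the column through $z_m$ contribute at most $C_d\vartheta$, where $C_d$ depends only on $d$. This is at most $1/2$ by the choice of $\epsilon$. Since $b_m$ is a neck, the other blocks contribute at most $C\sum_{j\ge R/4-1}T(1+j)^{d+1}e^{-cj}$. This is at most $1/2$ for large $R$, because $T$ is polynomial in $R$. Hence $\mathbb P(N\ge k/2)\le e^{-k}$.

Fix a block $q_0\in[V]$. Let $\mathcal X$ be the event that, for some $s\ge k$, a $*$-connected set of $s$ far bad blocks comes within $sL$ of $q_0$. A union bound gives $\mathbb P(\mathcal X)\le Ce^{-k}$.

*Step 2: an open plug at a clean neck prevents $\mathcal E$.* Suppose that $\omega\notin\mathcal X$ and that $m$ is clean for $\omega$. Let $\omega'$ agree with $\omega$ outside the plugs and have all edges of $O_m$ open. We claim that $\omega'\notin\mathcal E$.

Suppose instead that a cluster $\mathcal C$ of $\omega'$ realises $\mathcal E$, and put $\Gamma=\Gamma(\mathcal C)$. The cluster meets all of $H_{b_1},\dots,H_{b_k}$. Thus it has diameter greater than $40L$, and $|\Gamma|\ge k$ by (Γ1). The far blocks of $\Gamma$ are bad for $\omega'$, and hence for $\omega$.

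First, $\Gamma$ contains a near block. Otherwise the connected set $[V]$, which meets $[\mathcal C]$, would avoid $\Gamma$. Then $q_0$ would not be in the infinite component of the complement of $[\mathcal C]$. So $\Gamma$ would meet both half-lines from $q_0$ parallel to $e_1$, and $\mathcal X$ would occur.

Every far block of $\Gamma$ is therefore joined by far bad blocks to a block within $101L$ of $V$. Since $m$ is clean, every $q\in\Gamma$ whose cube $Q(q)$ meets $H_{b_m}$ is near.

Next, $\mathcal C$ contains a vertex $y\in H_{b_m}$ with $\varrho_m(y)\ge50L$. Indeed, any other vertex of $\mathcal C\cap H_{b_m}$ lies in $O_m$, and then $\mathcal C$ contains all of $O_m$. Consider the half-line from $y$ on which $h$ is constant and whose transverse direction is $y^\perp-z_m^\perp$. By (Γ1), it meets $Q(q)$ for some $q\in\Gamma$. This block is near, $|h(q-z_m)|\le4dL+1$, and $\varrho_m(q)\ge46L$. It follows that $q$ is in the collar.

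All collar blocks are good for $\omega$, since a bad one would spoil $m$. Also $\omega'\ge\omega$ around the collar. We check that $\mathcal C$ contains an $\omega$-arm of some collar block.

- If $\mathcal C$ meets $O_m$, it contains $O_m$. It then contains the whole cube $Q$ of some collar block, and hence that block's arm.
- If $\mathcal C$ avoids $O_m$, its $\omega'$-arm at $q$ is an $\omega$-arm.

By (G) and the connectedness of the collar, $\mathcal C$ contains an arm of every neighbour of every collar block. So all neighbours of $q$ lie in $[\mathcal C]$. This contradicts $q\in\Gamma$ and proves the claim.

*Step 3: conclusion.* Call $m$ *effective* if $\mathcal E$ fails for every configuration that agrees with $\omega$ outside the plugs and has $O_m$ open. This property depends only on the edges outside the plugs.

By Steps 1 and 2, at least $k/2$ indices are effective, except with probability $Ce^{-k}$. Condition on the edges outside the plugs. By property 2, the events that the plugs are entirely open dominate independent trials with success probability $c>0$. Hence $\mathbb P(\mathcal E)\le Ce^{-k}+(1-c)^{k/2}$. ∎

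## 6. Long clusters have many necks

Fix $t\in\partial K_\beta$. By lattice symmetry, assume $t_1=\|t\|$, and use the height function $h(y)=t\cdot y/t_1$. By (5), $c\le t_1\le C$.

**Proposition 8.** *For large $R$ there is $\eta=\eta(R)>0$ with the following property. Call $\gamma:0\to x$ exceptional unless it has at least $\eta|x|$ necks in $[R/2,h(x)-R/2]$ at mutual distance at least $R$. The exceptional animals have total weight at most $C_Re^{-t\cdot x-c_R|x|}$.*

*Proof.* Put $n=\lfloor h(x)\rfloor$. If $h(x)$ is less than a small constant times $|x|$, the claim follows from $G(x)\le Ce^{-c|x|}$. We may therefore assume that $n\ge c|x|$, and also that $n$ is large in terms of $R$.

By Lemma 3, there is a constant $M$ such that the animals of size greater than $Mn$ have total weight at most $Ce^{-t\cdot x-n}$.

For a residue $r$ modulo $R$, let $\mathcal A_r(\gamma)$ be the set of admissible $b\equiv r$ in $[R/2,n-R/2]$.

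**Step 1: many admissible heights.** We bound the weight of the class $\mathcal B$ of animals with size at most $Mn$ and $|\mathcal A_r|<n/(4R)$ for every $r$. All choices below are made by a fixed rule.

*Cutting.* Let $\Theta=(200M)^{d+1}$. A layer $j$ violates $\Theta$-temperedness for at most $2N_j^{1/(d+1)}/(200M)$ integers. So at most $n/100$ integers are not $\Theta$-tempered. Choose a residue class modulo $R$ containing at most $n/(100R)$ of them. Let $a_1<\dots<a_k$ be its $\Theta$-tempered members in $[2,n-2]$.

The layers $H_{a_i}$ separate the remaining layers into slabs numbered $0,\dots,k$. Call slab $i$ *standard* if $1\le i<k$ and $a_{i+1}-a_i=R$. There are at least $0.9n/R$ standard slabs, and $k\le2n/R$.

For large $R$, temperedness of $a_i$ shows that a standard slab contains at most $R^{d+3}$ vertices and that its midpoint $a_i+R/2$ is $T$-tempered. For $\gamma\in\mathcal B$, at least $n/(2R)$ standard slabs therefore have a midpoint that is not narrow.

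Let $X=V(\gamma)\cap\bigcup_iH_{a_i}$, so that $|X|\le\Theta k$. Call the components of $\gamma-X$ *pieces*. Let $Y$ be the set of vertices outside $X$ joined to $X$ by an edge of $\gamma$. Every piece meets $Y$, and $\partial(\gamma-X)\subset Y\cup\{0,x\}$. Each slab contains at most $C$ points of $Y$.

*Keeping one or two pieces in each slab.* A path from $0$ to $x$ provides a piece $\chi_i$ in each slab $i$, containing distinct points $u_i,v_i\in Y\cup\{0,x\}$. Here $u_0=0$ and $v_k=x$, and otherwise $u_i\in H_{a_i+1}$ and $v_i\in H_{a_{i+1}-1}$. Thus
$$\sum_{i=0}^kt\cdot(v_i-u_i)\ge t\cdot x-3t_1k.\tag{6}$$

Consider a standard slab whose midpoint is not narrow. The window of the midpoint contains a vertex $y$ of $\gamma$ with $\|y^\perp-u_i^\perp\|>D$. Keep also the piece $\chi_i'$ containing $y$. It contains a point $u_i'\in Y$, and $\|y-u_i'\|\ge(R/4-1)/d$.

Both pieces have at most $R^{d+3}$ vertices, so a coordinate slab of width $D/2$ separates them. By Lemma 5, their vertex sets have $I\le1$ when $R$ is large.

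Let $\gamma'$ be the union of all kept pieces. Applying Corollary 6 at each $a_i$, we obtain
$$W(\gamma')\le e^{Ck}\prod_iW(\chi_i)\prod_iW(\chi_i').\tag{7}$$

*Energy.* The *record* of $\gamma$ consists of:

- the set $X$ and the labelled edges of $\gamma$ touching $X$;
- the list of slabs with two kept pieces;
- the sets $\partial\chi_i,\partial\chi_i'$ and the points $u_i,v_i,u_i'$.

The record determines $Y$ and $\partial(\gamma-X)$. Together with $\gamma-X$, it determines $\gamma$.

Fix a record. Use $W(\gamma)\le e^{Ck}W(\gamma-X)$, and sum out the discarded pieces by Lemma 2(c). Then apply (7), and sum each kept piece by Lemma 2(a).

By (1), $\chi_i$ contributes at most $e^{-t\cdot(v_i-u_i)}$. After summing over $y$, each $\chi_i'$ contributes at most $Ce^{-cR}<1$. By (6), the animals of $\mathcal B$ with this record have total weight at most
$$e^{-t\cdot x}\,e^{Ck}\,(Ce^{-cR})^{n/(2R)}.\tag{8}$$

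*Entropy.* Given $X$, there are at most $e^{Ck}$ records. To count the sets $X$, traverse a spanning tree of $\gamma$ depth-first from $y_0=0$. List the successive visits $y_1,\dots,y_p$ to $X$. Then $p\le2d|X|\le Ck$.

Between consecutive visits the traversal stays in one slab, and each slab is used at most $C$ times. An inner slab has at most $C(a_{i+1}-a_i)^{d+2}$ vertices, and an end slab has at most $(Mn)^{d+1}$. Since $n/(k-1)\le2R$, the inequality of arithmetic and geometric means gives
$$\prod_l(1+\|y_{l+1}-y_l\|)\le\Pi:=n^CR^{Ck}.$$
The number of sequences satisfying this bound is at most
$$\Pi^{d+1}\sum_{p\le Ck}\Big(\sum_{y\in\mathbb Z^d}(1+\|y\|)^{-d-1}\Big)^p\le\Pi^{d+1}e^{Ck}.$$

Combining this with (8), the weight of $\mathcal B$ is at most
$$n^Ce^{-t\cdot x}\exp\Big(Cn\frac{\log R}{R}-cn\Big).$$
The constants do not depend on $R$. For large $R$ and $n$, this is at most $e^{-t\cdot x-cn/2}$.

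**Step 2: from admissible heights to necks.** Fix $r$, and let $b\in\mathcal A_r(\gamma)$ be a height that is not a neck. Take a cylinder witnessing that $b$ is narrow. Replace the part of $\gamma$ inside the window by the subgraph induced on:

- the vertices of the cylinder in the two lowest and the two highest layers of the window;
- the vertices of the axis of the cylinder in the window.

Two consecutive layers of a cylinder form a connected graph, because $|h(e_i)|\le1$. So the new part is connected. It contains the inner endpoints of all edges of $\gamma$ that leave the window, and we keep those edges. The resulting graph is connected.

Label the new edges even. The vertices with the wrong parity lie in the new part and are even in number. Pair them, and flip the labels along paths in the new part. This produces an animal $0\to x$ with a neck at $b$.

The modified layers have $N_j\le T$ both before and after the surgery. So the surgery does not affect the $T$-temperedness of any integer. It therefore preserves $\mathcal A_r$, and the only change to the set of necks in $\mathcal A_r$ is the addition of $b$. The image determines the cylinder, so the surgery is at most $C_R$-to-one. It changes weights by a factor of at most $C_R$.

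Let $\mathsf w(\mathcal A,\mathcal N)$ be the total weight of the animals with $\mathcal A_r=\mathcal A$ whose set of necks in $\mathcal A$ is $\mathcal N$. We have shown that
$$\mathsf w(\mathcal A,\mathcal N\cup\{b\})\ge c_R\,\mathsf w(\mathcal A,\mathcal N)\qquad(b\in\mathcal A\setminus\mathcal N).$$
Given $\mathcal A$, the set of necks thus dominates an independent Bernoulli subset of $\mathcal A$ with positive density.

By Chernoff's bound, for small $\eta$ the animals with $|\mathcal A_r|\ge n/(4R)$ and fewer than $\eta|x|$ necks in $\mathcal A_r$ have total weight at most $e^{-c_Rn}G(x)$. Sum over $r$ and use (1). ∎

We now fix $R$ and drop it from the notation.

## 7. The renewal equation and the mass gap

A *cut point* of $\gamma:u\to v$ is a vertex $z$ such that $h(u)<h(z)<h(v)$ and every other vertex $y$ has $|h(y-z)|\ge1$. The neck points in Proposition 8 are cut points.

List the cut points as $z_1,\dots,z_k$ by increasing height, and put $z_0=u$ and $z_{k+1}=v$. They split $\gamma$ into animals $\gamma_0,\dots,\gamma_k$. Since every pattern has an even number of sources, $\gamma_i:z_i\to z_{i+1}$.

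Let $w_0=\Phi(\{0\})^2$, and define
$$\psi_{i,j}=2\log\Phi\big(V(\gamma_i)\cup\dots\cup V(\gamma_j)\big)\quad(i\le j),\qquad\psi_{i,i-1}=\log w_0,$$
$$U_{ij}=\psi_{i-1,j}-\psi_{i,j}-\psi_{i-1,j-1}+\psi_{i,j-1}\qquad(1\le i\le j\le k).$$
The number $U_{ij}$ depends only on $\gamma_{i-1},\dots,\gamma_j$. It has the form $2I(A,B|F)$ with the non-adjacent sets $A=V(\gamma_{i-1})\setminus\{z_i\}$ and $B=V(\gamma_j)\setminus\{z_j\}$. Hence $U_{ij}\ge0$ by Lemma 4.

Telescoping gives
$$W(\gamma)=w_0^{-k}\prod_{i=0}^kW(\gamma_i)\prod_{i\le j}e^{U_{ij}},\tag{9}$$
and, for $a\le b$,
$$\sum_{i\le a,\ j\ge b}U_{ij}=2I(A,B|F).\tag{10}$$
In (10), $A$ is the part of $V(\gamma)$ strictly below $z_a$, $B$ is the part strictly above $z_b$, and $F$ is the rest.

Expand $e^{U_{ij}}=1+(e^{U_{ij}}-1)$ in (9). A *decorated animal* is an animal together with a set $\mathcal J$ of intervals $[i,j]\subset\{1,\dots,k\}$. Its weight is
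$$w_0^{-k}\prod_iW(\gamma_i)\prod_{[i,j]\in\mathcal J}(e^{U_{ij}}-1).$$
Equivalently, $\gamma$ has weight $W(\gamma)$, and each interval is present independently with probability $1-e^{-U_{ij}}$. A cut point is a *renewal point* if its index lies in no interval of $\mathcal J$.

Call $\gamma:u\to v$ *pointed at $u$* if all other vertices have height at least $h(u)+1$. Call it *pointed at $v$* if all other vertices have height at most $h(v)-1$.

Glue an animal $u\to z$ to an animal $z\to v$, both pointed at $z$. The cut points of the result are $z$ and the cut points of the two parts. For decorated animals, this gluing is a bijection onto those with a renewal point at $z$. The weights multiply, with an extra factor $w_0^{-1}$.

For $x\neq0$, let $E(x)$ be the total weight of the decorated animals $0\to x$ with no renewal point, and put $E(0)=G(0)$. Among these animals:

- let $E_-(x)$ be the weight of those pointed at $x$;
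- let $w_0E_+(x)$ be the weight of those pointed at $0$;
- let $w_0P(x)$ be the weight of those pointed at both ends.

These three functions are zero at the origin. Lemma 2(b) gives the exact identity
$$G=E+\sum_{m\ge0}E_-*P^{*m}*E_+ .\tag{11}$$

**Theorem 9 (mass gap).** *Uniformly in $\beta\in J$ and $t\in\partial K_\beta$, each of $E,E_\pm,P$ is at most $Ce^{-t\cdot x-c|x|}$.*

*Proof.* It suffices to treat $E$. Take an animal with $k$ necks as in Proposition 8. By that proposition and (1), it suffices to show that the random intervals cover all $k$ neck points with probability at most $Ce^{-ck}$.

For $1\le m\le m'\le k$, let $\xi_{mm'}$ indicate that some interval of $\mathcal J$ covers exactly the neck points $m,\dots,m'$. These variables are independent.

By (10) and Lemma 7, $\mathbb P(\xi_{mm'}=1)\le Ce^{-c(m'-m)}$. At a single neck point $z$, Corollary 6 gives $I(A,B|\{z\})\le I(A,B)+C\le C$. So (10) also gives $\mathbb P(\xi_{mm'}=0)\ge c_0>0$.

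Let $\Xi=\sum_{m'-m\ge l}(m'-m+1)\xi_{mm'}$. If $l$ is a large constant, then
$$\mathbb E\,e^{c\,\Xi/2}\le\exp\Big(k\sum_{r\ge l}Ce^{-cr+c(r+1)/2}\Big)\le e^{ck/8}.$$
Hence $\mathbb P(\Xi\ge k/2)\le e^{-ck/8}$.

Condition on the variables in $\Xi$, and suppose that $\Xi<k/2$. Choose at least $k/(2l)$ indices that they leave uncovered, at mutual distance at least $l$. No remaining variable covers two of these indices. Each of them therefore stays uncovered independently, with probability at least $c_0^{\,l^2}$. ∎

## 8. Proof of Theorem 1(a) and (b)

Write $\mathbb D(t,\rho)$ for the complex polydisc with centre $t$ and radius $\rho$.

**Proposition 10.** *There are $\rho,C>0$ such that the following hold for all $\beta\in J$ and $t\in\partial K_\beta$.*

1. *The function $1/\hat G_\beta$ continues to a holomorphic function $f_\beta$ on $\mathbb D(t,\rho)$, with $|f_\beta|\le C$.*
2. *The real zeros of $f_\beta$ there are the points of $\partial K_\beta$. At each of them, $-\nabla f_\beta$ is a nonzero outer normal, and the principal curvatures are positive.*
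3. *$\hat G_\beta$ continues holomorphically near $t+i\theta$ for every real $\theta\notin2\pi\mathbb Z^d$.*

*Proof.* By Theorem 9, the transforms $\hat E,\hat E_\pm,\hat P$ are holomorphic and bounded by $C$ for $|\operatorname{Re}\zeta-t|<c$. A single odd edge shows that $\hat E_\pm(t)\ge c$.

Let $s$ be real and close to $t$. By (11), $\hat G(s)<\infty$ if and only if $\hat P(s)<1$. The function $P$ is supported on $\{h\ge1\}$, so $t\cdot\nabla\hat P(s)>0$. With (B), this shows that near $t$ we have $\operatorname{int}K_\beta=\{\hat P<1\}$ and $\partial K_\beta=\{\hat P=1\}$.

Next, $P(x)>0$ whenever $h(x)\ge4$. To see this, take the subgraph induced on
$$\{0,x\}\cup\{y:1\le h(y)\le h(x)-1,\ \|y^\perp\|\le\|x^\perp\|+1\},$$
and make the edges of one path from $0$ to $x$ odd and the others even. This animal is pointed at both ends and has no cut point.

So the support of $P$ generates $\mathbb Z^d$. Consequently, the Hessian of $\hat P$ is positive definite at real points, and $\hat P(t+i\theta)\ne1$ for $\theta\notin2\pi\mathbb Z^d$. Finally, (11) gives
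$$\hat G=\hat E+\frac{\hat E_-\hat E_+}{1-\hat P},\qquad f_\beta=\frac{1-\hat P}{\hat E_-\hat E_++\hat E\,(1-\hat P)}.$$
The last denominator is at least $c$ at $t$. By Cauchy's estimate, its modulus is at least $c/2$ on a polydisc of uniform radius. All three claims follow. ∎

Fix $\beta=\beta_0$ and write $f=f_\beta$. For $x\ne0$, let $t$ be the unique point of $\partial K_\beta$ with outer normal $\nu=x/|x|$. Then $t\cdot x=\tau(x)$. By symmetry, assume $x_1=\|x\|$.

Near $t$, the zero set of $f$ is a graph $\zeta_1=\varphi(\zeta^\perp)$. Here $\nabla\varphi(t^\perp)=-x^\perp/x_1$, and $\mathsf H=-\nabla^2\varphi(t^\perp)$ is positive definite. For small $\delta>0$, Fourier inversion gives
$$G(x)=(2\pi)^{-d}\int_{[-\pi,\pi]^d}\hat G(\zeta)e^{-\zeta\cdot x}\,d\theta,\qquad\zeta=t-\delta e_1+i\theta.$$

Choose $\delta$ small and then $\theta_0$ small. For $|\theta^\perp|\le\theta_0$, move the $\zeta_1$-contour to $\operatorname{Re}\zeta_1=t_1+\delta$. By Proposition 10, it crosses only the simple pole $\varphi(t^\perp+i\theta^\perp)$, which is within $\delta/2$ of $t_1$. For the other $\theta^\perp$, part 3 lets us move it to $\operatorname{Re}\zeta_1=t_1+\delta'$, for some $\delta'>0$, without crossing a pole. By compactness of $\partial K_\beta$, these choices are uniform in $\nu$. Therefore
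$$G(x)=(2\pi)^{1-d}\int_{|\theta^\perp|\le\theta_0}\frac{e^{-x_1\varphi(\zeta^\perp)-x^\perp\cdot\zeta^\perp}}{-\partial_1f(\varphi(\zeta^\perp),\zeta^\perp)}\,d\theta^\perp+O\big(e^{-\tau(x)-c|x|}\big).$$

The exponent equals $-\tau(x)-x_1\big(\tfrac12\theta^\perp\cdot\mathsf H\theta^\perp+O(|\theta^\perp|^3)\big)$. Laplace's method, in which the odd terms integrate to zero, gives
$$G(x)=\frac{e^{-\tau(x)}\,(1+O(|x|^{-1}))}{(2\pi x_1)^{(d-1)/2}\,|\partial_1f(t)|\,\sqrt{\det\mathsf H}}.$$
The Gauss curvature of $\partial K_\beta$ at $t$ is $\kappa_\beta(t)=\nu_1^{d+1}\det\mathsf H$, and $|\partial_1f(t)|=\nu_1|\nabla f(t)|$. This proves (a), with
$$\Psi_\beta(\nu)=\frac1{(2\pi)^{(d-1)/2}\,|\nabla f_\beta(t)|\,\sqrt{\kappa_\beta(t)}}.\tag{12}$$

For (b), take $\nu=e_1$, so that $t=\tau(e_1)e_1$ by symmetry. The same contour shift at $\theta^\perp=0$ gives (b), with $a=1/|\partial_1f(t)|$. ∎

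## 9. Proof of Theorem 1(c)

We use the classical two-constants theorem, applied in the upper and lower half-discs, in the following form.

**(TC)** For $r>0$ and $\eta\in(0,1)$ there is $r'>0$ with the following property. Suppose that $g$ is holomorphic with $|g|\le a$ on $\{|\beta-\beta_0|<r\}$, and that $|g|\le b\le a$ on the real diameter. Then $|g|\le b^{1-\eta}a^\eta$ on $\{|\beta-\beta_0|<r'\}$.

*Step 1: a crude complex bound.* Take a shortest lattice path from $0$ to $x$. In the Edwards–Sokal coupling, the edges are independent given the spins, and $2\omega_{uv}/p-1$ has conditional mean $\sigma_u\sigma_v$. Hence
$$\langle\sigma_0\sigma_x\rangle^+_\beta=\phi_\beta\Big[\prod_{e\in\text{path}}(2\omega_e/p-1)\Big].$$
Expand the product and apply (D). On a disc around $\beta_0$ that does not depend on $x$, the function $G_\beta(x)$ is holomorphic and
$$|G_\beta(x)|\le e^{C(1+|x|)}.\tag{13}$$

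*Step 2: continuity of $K_\beta$.* Fix $t^0\in\partial K_{\beta_0}$. For real $\beta\in J$, let $t_\beta=\lambda_\beta t^0\in\partial K_\beta$, with $\lambda_\beta>0$. We show that $\lambda_\beta\to1$ as $\beta\to\beta_0$.

By (5), $\lambda_\beta$ is bounded above and away from zero. Let $\lambda$ be a subsequential limit. For small $\delta>0$, Proposition 10 and Cauchy's estimate give $|f_\beta((1-\delta)t_\beta)|\le C\delta$. By (1) and (5), the terms of the series $\hat G_\beta((1-\delta)t_\beta)$ are at most $e^{-c\delta|x|}$. Dominated convergence gives
$$(C\delta)^{-1}\le\hat G_{\beta_0}\big((1-\delta)\lambda t^0\big)<\infty$$
for all small $\delta$. This forces $\lambda=1$.

*Step 3: joint analyticity at an interior point.* Put $t^1=(1-\delta)t^0$, with $\delta>0$ so small that $\|t^1-t^0\|<\rho/8$. By Step 2, (1) and (5),
$$G_\beta(x)e^{t^1\cdot x}\le e^{-c\delta|x|}$$
for real $\beta$ near $\beta_0$. By (13) and (TC) with $\eta$ small,
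$$|G_\beta(x)e^{t^1\cdot x}|\le Ce^{-c\delta|x|/2}$$
on a complex disc around $\beta_0$ that does not depend on $x$.

Thus $\hat G_\beta(\zeta)$ is jointly holomorphic near $(\beta_0,t^1)$, and it is positive at that point. So $f(\beta,\zeta)=1/\hat G_\beta(\zeta)$ is holomorphic and bounded on $\mathbb D(\beta_0,r)\times\mathbb D(t^1,r)$ for some $r<\rho/2$.

*Step 4: continuation across the pole.* Expand
$$f(\beta,\zeta)=\sum_\alpha a_\alpha(\beta)(\zeta-t^1)^\alpha$$
over multi-indices $\alpha$, with total degree $|\alpha|$. The coefficients are holomorphic on $\mathbb D(\beta_0,r)$, with $|a_\alpha|\le Cr^{-|\alpha|}$.

For real $\beta$ near $\beta_0$, Step 2 gives $\mathbb D(t^1,\rho/2)\subset\mathbb D(t_\beta,\rho)$. Proposition 10 then gives the better bound $|a_\alpha(\beta)|\le C(\rho/2)^{-|\alpha|}$.

Apply (TC) with $\eta$ so small that $(\rho/2r)^\eta\le2$. We obtain $|a_\alpha(\beta)|\le C(\rho/4)^{-|\alpha|}$ on a complex disc around $\beta_0$ that does not depend on $\alpha$. Hence $f$ is jointly holomorphic near $(\beta_0,t^0)$. For real $\beta$ it coincides there with $f_\beta$.

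*Step 5: polar duality.* Let $x^0$ be an outer normal to $K_{\beta_0}$ at $t^0$. For $(\beta,x)$ near $(\beta_0,x^0)$, consider the equations
$$\nabla_tf(\beta,t)+\lambda x=0,\qquad f(\beta,t)=0$$
in the unknowns $(t,\lambda)$. At $(\beta_0,x^0)$ they have a solution with $t=t^0$ and $\lambda>0$.

Suppose that $(v,s)$ is in the kernel of the Jacobian there. Then $v\cdot x^0=0$ and $\nabla_t^2f\,v+sx^0=0$. So $v$ is tangent to $\partial K_{\beta_0}$ and $v\cdot\nabla_t^2f\,v=0$. Positive curvature forces $v=0$, and then $s=0$.

The analytic implicit function theorem gives a real analytic solution $t(\beta,x)$. By Proposition 10, it is the point of $\partial K_\beta$ with outer normal $x/|x|$. Hence $\tau_\beta(x)=t(\beta,x)\cdot x$ is jointly analytic. So is $\Psi_\beta$, because (12) expresses it analytically through the first two derivatives of $f$ at $t(\beta,x)$. Since $\beta_0$ and $t^0$ were arbitrary, this proves (c). ∎
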